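# Linearization and first-order rigidity for automorphisms of parabolic geometries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an automorphism of a non-flat real-analytic parabolic geometry is linearizable at each of its fixed points, after passing to a twistor space if the parabolic is not maximal. In particular, a conformal transformation or vector field of a real-analytic metric of any signature is linearizable at its fixed points unless the metric is conformally flat. For every smooth regular normal parabolic geometry with simple model algebra, a nontrivial automorphism tangent to the identity forces flatness on an open set adherent to the fixed point. Together with a smooth counterexample to linearization, this answers all three questions of Melnick and Neusser.

## 1. Introduction

Throughout, $\mathfrak g$ is a real simple Lie algebra and $\mathfrak p$ is a proper parabolic subalgebra. A *geometry* is a smooth regular normal parabolic geometry of type $(\mathfrak g,P)$ on a manifold $M$. Its curvature is $\kappa$ and its harmonic curvature is $\kappa_H$.

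Melnick and Neusser [MN, §5] asked three questions.

1. On an irreducible geometry, does a nontrivial flow with a higher-order fixed point force flatness on an open set having that point in its closure? They conjectured that it does.
2. Can a nowhere flat irreducible geometry carry a flow that is not linearizable at a fixed point?
3. On a nowhere flat geometry of arbitrary type, is every infinitesimal automorphism determined by its 1-jet at a point?

Here *nowhere flat* means flat on no nonempty open set.

### Previous results

Cases of Questions 1 and 3 were proved by Nagano–Ochiai [NO] for projective structures, by Beloshapka [B] and Loboda [L] for real-analytic CR hypersurfaces, and by Frances–Melnick [FM] for conformal structures. Further cases are in Čap–Melnick [CM] and in [MN]. Kruglikov and The [KT2] proved 1-jet determination of infinitesimal automorphisms at points where $\kappa_H\neq0$. They also proved it at all points for several classes of non-flat geometries, including torsion-free and parabolic contact ones. Erickson [Er] treated individual automorphisms with certain isolated higher-order fixed points.

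Less was known about linearization. For real-analytic metrics that are not conformally flat, Frances and Melnick [FM, Theorems 1.2 and 1.3] linearized conformal vector fields in Lorentzian signature, and in general signature when the linear part is semisimple. Their Lorentzian theorem is the starting point of the recent local Ferrand–Obata theorem [DFMPZ]. For real-analytic CR hypersurfaces there is Ezhov's linearization theorem [E1].

### New results

**Theorem A (linearization).** *Let $\varphi$ be a local automorphism fixing $x$, or an infinitesimal automorphism vanishing at $x$. Suppose that $\kappa_H$ does not vanish to infinite order at $x$.*

1. *If $\mathfrak p$ is a maximal parabolic subalgebra, then $\varphi$ is linear in suitable normal coordinates centred at $x$.*
2. *Let $\mathfrak p$ be arbitrary and the geometry real-analytic. The nonzero components of $\kappa_H$ determine a proper parabolic $\mathfrak q\supseteq\mathfrak p$ such that, near $x$, the geometry is a correspondence space over a geometry of type $(\mathfrak g,Q)$. On this twistor space, $\varphi$ is linear in suitable normal coordinates.*

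Part 1 covers all irreducible geometries. It also covers partially integrable almost CR structures of hypersurface type, quaternionic contact structures and $(2,3,5)$-distributions. The coordinates may depend on $\varphi$: by [E2], a whole isotropy group need not be simultaneously linearizable.

**Corollary.** *Let $(M,g)$ be a connected real-analytic pseudo-Riemannian manifold of dimension at least $3$ and any signature. If $g$ is not conformally flat, then every local conformal transformation is analytically linearizable at each fixed point, and every conformal vector field at each zero.*

The flat case is covered by Liouville's theorem. So this answers the normal form question [FM, Question 1.1] for all real-analytic metrics.

**Theorem B (smooth rigidity).** *Let $\varphi$ be a local automorphism of a geometry of any type, with $\varphi(x)=x$. Suppose that $\{(D_x\varphi)^n\}_{n\in\mathbb Z}$ is bounded. Then either $\varphi$ is linear in suitable normal coordinates at $x$, or the geometry is flat on an open set whose closure contains $x$.*

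*In particular, on a nowhere flat geometry, germs of automorphisms and of infinitesimal automorphisms are determined by their 1-jets at any point.*

This answers Questions 1 and 3 affirmatively, even for automorphisms not contained in a flow. It also extends the dichotomy of [FM, Theorem 1.4] to every type of geometry.

**Theorem C (properness).** *The automorphism group of a connected non-flat real-analytic geometry acts freely and properly on the linear frame bundle of $M$.*

**Theorem D.** *There is a smooth, nowhere conformally flat Lorentzian metric near $0\in\mathbb R^3$ with a conformal vector field that vanishes at $0$ and is not linearizable there.*

Thus the answer to Question 2 is yes in the smooth category and no in the analytic category. By Theorem A, smooth examples occur only at points where $\kappa_H$ vanishes to infinite order. Section 8 shows that Theorem A(2) is sharp for split forms of rank at least $3$.

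The method is to treat the entire infinite jet of the curvature as a vector in a graded module, and to prove that a non-linearizable unipotent isotropy fixes no nonzero vector there.

## 2. Conventions and cited facts

Our general reference is [CS]. Write
$$\mathfrak g=\mathfrak g_{-k}\oplus\dots\oplus\mathfrak g_k=\mathfrak g_-\oplus\mathfrak g_0\oplus\mathfrak p_+,$$
with grading element $E$. Let $\pi:B\to M$ be the Cartan bundle and $\omega$ the Cartan connection.

Dividing $B$ by the kernel of $\mathrm{Ad}|_P$ changes nothing on $M$. So we regard $P$ as an open subgroup of the real algebraic group of automorphisms of $\mathfrak g$ preserving $\mathfrak p$. It acts on the affine space $E+\mathfrak p_+$. The stabilizer of $E$ is $G_0$, and $P_+=\exp\mathfrak p_+$ acts simply transitively. We will use twice the elementary fact that a semisimple linear map preserving an affine subspace has a fixed point in it.

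For $Y\in\mathfrak g$, put $\tilde Y=\omega^{-1}(Y)$, and let $\exp(b,Y)$ be its time-one flow from $b$. The curvature takes values in $\Lambda^2(\mathfrak g/\mathfrak p)^*\otimes\mathfrak g=\Lambda^2\mathfrak p_+\otimes\mathfrak g$, and
$$[\tilde Y_1,\tilde Y_2]=\omega^{-1}\big([Y_1,Y_2]-\kappa(Y_1,Y_2)\big).\tag{1}$$
For $p\in P$, and for a local automorphism $\varphi$ defined along the path in question,
$$\exp(bp,Y)=\exp(b,pY)\,p,\qquad \varphi(\exp(b,Y))=\exp(\varphi(b),Y).\tag{2}$$

The charts $\mathfrak g_-\ni Y\mapsto\pi\exp(b,Y)$ are the *normal coordinates*. If $\varphi(b)=bp$, we call $p$ the *holonomy* of $\varphi$ at $b$. Changing $b$ in its fibre conjugates $p$, and $D\varphi$ is given by the action of $p$ on $\mathfrak g/\mathfrak p$. If $p\in G_0$, then (2) shows that $\varphi$ is linear in the normal coordinates at $b$.

The functions $D^m\kappa(Y_1,\dots,Y_m)=\tilde Y_1\cdots\tilde Y_m\kappa$ are $P$-equivariant and invariant under automorphisms. The same holds for $D^m\kappa_H$.

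Normality says that $\partial^*\kappa=0$, and $\kappa_H$ is the class of $\kappa$ in $H_2(\mathfrak p_+,\mathfrak g)$. The algebra $\mathfrak p_+$ acts trivially on this space. Choose a Cartan subalgebra $\mathfrak h\subset(\mathfrak g_0)_{\mathbb C}$ and positive roots whose root spaces lie in $\mathfrak p_{\mathbb C}$. Let $\rho$ be half their sum, $e_\alpha$ the root vectors, and $r_\alpha$ the reflections. We use three published results.

**(F1)** [CS, Theorem 3.1.12]. If $\kappa_H$ vanishes over an open set, so does $\kappa$.

**(F2)** (Kostant [Ko]). The module $H_2(\mathfrak p_+,\mathfrak g)_{\mathbb C}$ is a sum of pairwise non-isomorphic irreducible modules $V$. They are indexed by the highest root $\theta$ of a simple ideal of $\mathfrak g_{\mathbb C}$, together with a Weyl group element $w=r_\alpha r_\beta$ of length two such that $\alpha$ and $r_\alpha\beta$ are roots of $\mathfrak p_+$. The harmonic representative of a lowest weight vector of $V$, and its weight, are
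$$\phi_V=e_\alpha\wedge e_{r_\alpha\beta}\otimes e_{-w\theta},\qquad \mu=\rho-w(\theta+\rho).$$

**(F3)** (Čap [C, §§2–3]). Let $\mathfrak q\supseteq\mathfrak p$ be parabolic. If the harmonic representative of $\kappa_H$ vanishes on insertion of elements of $\mathfrak q$, then $\kappa(\mathfrak q,\cdot)=0$. In that case the geometry is locally a correspondence space over a normal geometry of type $(\mathfrak g,Q)$. This *twistor space* is the local leaf space of the foliation defined by $\mathfrak q/\mathfrak p$.

For any irreducible $(\mathfrak g_0)_{\mathbb C}$-module $V$ with lowest weight $\mu$, put
$$\Sigma_V=\{\gamma\text{ simple}:\mu(\gamma^\vee)>0\}.$$
These simple roots have degree one. Let $\mathfrak l_V$ be the span of $\mathfrak h$ and the root spaces of roots that involve no element of $\Sigma_V$. It is the Levi factor of the parabolic $\mathfrak q_V=\mathfrak l_V+\mathfrak p_{\mathbb C}$.

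For $V$ as in (F2), we have $\mu(\gamma^\vee)>0$ exactly when $w^{-1}\gamma<0$. Hence $\Sigma_V$ is the set of simple roots in $\{\alpha,r_\alpha\beta\}$. Both $\alpha$ and $r_\alpha\beta$ involve an element of this set, so
$$\Sigma_V\ne\emptyset,\qquad \phi_V\in\Lambda^2(\mathfrak q_V)_+\otimes\mathfrak g_{\mathbb C}.\tag{3}$$
We write $\kappa_V$ for the $V$-component of $\kappa_H$.

Finally, the kernel of the action of $\mathfrak p$ on $\mathfrak g/\mathfrak p$ is $\mathfrak g_k$. Indeed, by Killing duality it is the centralizer of $\mathfrak p_+$, and in each simple ideal of $\mathfrak g_{\mathbb C}$ this is the top graded piece. Moreover,
$$0\ne Z\in\mathfrak g_k\quad\Longrightarrow\quad Z\notin\mathfrak l_V\ \text{ for every $V$ in (F2).}\tag{4}$$
This is because $Z$ projects nontrivially to each simple ideal of $\mathfrak g_{\mathbb C}$, and a root of degree $k$ involves every degree-one simple root of its ideal.

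## 3. Two lemmas on infinite jets

In this section all Lie algebras are complexified. The parabolic is arbitrary; in Section 4 we apply the results with $\mathfrak q$ in place of $\mathfrak p$.

Let $V$ be a finite-dimensional irreducible $\mathfrak g_0$-module with integral weights, on which $\mathfrak p_+$ acts trivially. Let $\widehat J=\widehat J(V)$ be the space of linear maps $F$ from the tensor algebra $T(\mathfrak g)$ to $V$ such that
$$F\big(u(AY-YA-[A,Y])u'\big)=0,\qquad F(uA)=-A\,F(u)\tag{5}$$
for $A\in\mathfrak p$, $Y\in\mathfrak g$ and $u,u'\in T(\mathfrak g)$. This is the dual of a semiholonomic Verma module of Eastwood and Slovák [ES].

Let $f$ be a $V$-valued function near $b\in B$ with $\tilde Af=-Af$ for $A\in\mathfrak p$. By (1) and $\kappa(\mathfrak p,\cdot)=0$, the formula
$$j_bf(Y_1\cdots Y_m)=(\tilde Y_1\cdots\tilde Y_mf)(b)$$
defines an element of $\widehat J$. It is zero exactly when $f$ vanishes to infinite order at $b$.

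Each $Y\in\mathfrak g$ acts on $\widehat J$ by $(YF)(u)=-F(Yu)$. The commutator of the operators $A$ and $Y$ is the operator $[A,Y]$ whenever $A\in\mathfrak p$. In particular, $\widehat J$ is a $\mathfrak p$-module.

Grade $T(\mathfrak g)$ using the grading of $\mathfrak g$. Let $J_d$ consist of the $F\in\widehat J$ supported in degree $-d$. Using (5) to move letters in $\mathfrak p$ to the right, we see that $F$ is determined by its restriction to $T(\mathfrak g_-)$. The relations (5) respect the grading, so
$$\widehat J=\prod_{d\ge0}J_d,\qquad \dim J_d<\infty,\qquad \mathfrak g_jJ_d\subset J_{d+j}.$$
Put $J=\bigoplus_d J_d$. By the Poincaré–Birkhoff–Witt (PBW) theorem, $F\mapsto F(1)$ identifies $J_0$ with $V$, and the elements of $J_0$ factor through $U(\mathfrak g)$.

**Lemma 1.** *Let $Z\in\mathfrak g_j$ with $j>0$ and $Z\notin\mathfrak l_V$. If $0\neq F\in J$, then $e^ZF\notin J$. In particular, $Z$ is injective on $\widehat J$.*

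*Proof.* The operator $e^Z$ is defined on $\widehat J$ because $Z$ raises degrees. Since $Z\in\mathfrak p$, we have $e^ZY=(e^{\operatorname{ad}Z}Y)e^Z$ for all $Y\in\mathfrak g$. Therefore
$$S=\{F\in J:e^ZF\in J\}$$
is stable under all the operators $Y$.

Suppose $S\neq0$. The element $E$ acts on $J_d$ by $d$ plus a constant, so $S$ is graded. A nonzero homogeneous $F\in S$ is nonzero on some word in homogeneous elements of $\mathfrak g_-$. Applying the letters of this word to $F$ gives a nonzero element of $S\cap J_0$. By irreducibility, $J_0\subset S$.

Let $L\subset S$ be the graded subspace generated from $J_0$ by the operators $Y$. Its elements factor through $U(\mathfrak g)$, so $L$ is a genuine $\mathfrak g$-module. Since $L\subset S$, the element $Z$ acts locally nilpotently on $L$.

We now use the argument behind the Fernando–Kac subalgebra [F]. Let $\mathcal N$ be the set of ad-nilpotent elements of $\mathfrak g$ that act locally nilpotently on $L$, and let $\mathfrak s$ be its span. The set $\mathcal N$ is invariant under $e^{t\operatorname{ad}Y}$ for $Y\in\mathcal N\cup\mathfrak h$, since $e^{tY}$ is then defined on $L$. Hence $\mathfrak s$ is a subalgebra normalized by $\mathfrak h$.

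This subalgebra contains all negative root vectors, so $\mathfrak s+\mathfrak h$ is a parabolic containing the negative Borel subalgebra. It also contains $Z\notin\mathfrak l_V$. Therefore $e_\alpha\in\mathfrak s$ for some $\alpha\in\Sigma_V$.

Let $v\in J_0$ be a lowest weight vector, of weight $\mu$. Applying PBW to a basis of $\mathfrak s$ chosen in $\mathcal N$ shows that $U(\mathfrak s)v$ is finite-dimensional. On the other hand, $e_{-\alpha}v=0$. Normalizing $[e_\alpha,e_{-\alpha}]=\alpha^\vee$, we get
$$e_{-\alpha}e_\alpha^mv=-m\big(\mu(\alpha^\vee)+m-1\big)e_\alpha^{m-1}v .$$
Since $\mu(\alpha^\vee)>0$, all the vectors $e_\alpha^mv$ are nonzero. They have distinct degrees, a contradiction. Thus $S=0$.

Finally, if $ZF=0$ with $F\in\widehat J$, each homogeneous component of $F$ lies in $S$. ∎

The second lemma removes a nilpotent linear part.

**Lemma 2.** *Let $N,H,N^-\in\mathfrak g_0$ be an $\mathfrak{sl}_2$-triple with $[H,N]=2N$, or let all three be zero. Let $0\ne Z\in\mathfrak p_+$ satisfy $[N^-,Z]=0$. There is a nonzero homogeneous $Z'\in\mathfrak p_+$, independent of $V$, with the following property: if $N+Z$ is not injective on $\widehat J(V)$, then neither is $Z'$.*

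*Proof.* Write $Z=\sum Z_{j,m}$, where $Z_{j,m}\in\mathfrak g_j$ is killed by $\operatorname{ad}N^-$ and has $H$-weight $-m\le0$. Put
$$c=\max\Big\{\frac{m+2}{j}:Z_{j,m}\ne0\Big\},\qquad Z'_j=Z_{j,\,cj-2}.$$
Components with impossible indices are understood to be zero. Let $j_*$ be the largest $j$ with $Z'_j\ne0$, and set $Z'=Z'_{j_*}$.

Suppose $(N+Z)F=0$ with $F\ne0$. Let $F_{d,h}$ be the component of degree $d$ and $H$-weight $h$, and call $h+cd$ its *level*. The equation reads
$$NF_{d,h}=-\sum_{j,m}Z_{j,m}F_{d-j,\,h+m+2}.\tag{6}$$
Every component of $F$ on the right has smaller degree than $F_{d,h}$, and level at most that of $F_{d,h}$.

*Step 1: there is a lowest level.* In a finite-dimensional $\mathfrak{sl}_2$-module, $N$ is injective on each space of negative weight. So if $F_{d,h}\ne0$ and $h<0$, some component on the right of (6) is nonzero. By induction on $d$, every nonzero component of $F$ has level at least $0$. Since $c$ is rational, there is a least level $\ell$.

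Put $F'_d=F_{d,\,\ell-cd}$. These are not all zero, and (6) gives
$$NF'_d=-\sum_jZ'_jF'_{d-j}.\tag{7}$$

*Step 2: only finitely many $F'_d$ are nonzero.* For $0\ne v\in J_d$, let $\sigma(v)$ be the largest highest weight among the $\mathfrak{sl}_2$-isotypic components to which $v$ projects nontrivially. If $v$ has weight $h<0$, then $\sigma(v)\ge -h$ and $\sigma(Nv)=\sigma(v)$. The element $Z_{j,m}$ lies in an irreducible module of highest weight $m$. The Clebsch–Gordan rule therefore gives $\sigma(Z_{j,m}v)\le\sigma(v)+m$ whenever $Z_{j,m}v\neq0$.

Let $F'_d\ne0$ with $d>\ell/c$, so that $F'_d$ has negative weight. By (7), there is $1\le j\le k$ with $F'_{d-j}\neq0$ and
$$\sigma(F'_d)\le\sigma(F'_{d-j})+cj-2\le\sigma(F'_{d-j})+(c-2/k)\,j.$$
Iterate until the degree is at most $\ell/c$. This gives a constant $C$, independent of $d$, such that
$$cd-\ell\le\sigma(F'_d)\le C+(c-2/k)\,d .$$
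Hence $d$ is bounded.

*Step 3.* Let $d_*$ be the largest $d$ with $F'_d\ne0$. Equation (7) in degree $d_*+j_*$ says that $Z'F'_{d_*}=0$. ∎

## 4. Proof of Theorem A

Let $\varphi$ be a local automorphism with holonomy $p$ at $b\in\pi^{-1}(x)$.

**The parabolic $\mathfrak q$.** Let $\mathcal V$ be the set of components $V$ in (F2) with $j_b\kappa_V\ne0$. It is nonempty by hypothesis, and it is unchanged if $b$ is moved by $P_+$.

Complex conjugation and $p$ both permute $\mathcal V$. Also, $\mathfrak q_V$ does not depend on the choice of Cartan and Borel subalgebras in $\mathfrak p_{\mathbb C}$, because all choices are conjugate by inner automorphisms of $\mathfrak p_{\mathbb C}$. Consequently
$$\mathfrak q_{\mathbb C}=\bigcap_{V\in\mathcal V}\mathfrak q_V$$
defines a real parabolic $\mathfrak q\supseteq\mathfrak p$ preserved by $p$. It is proper by (3). It comes from a grading $\mathfrak g=\mathfrak q_-\oplus\mathfrak q_0\oplus\mathfrak q_+$, with grading element $E_{\mathfrak q}$, for which
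$$\mathfrak q_+\subset\mathfrak p_+,\qquad(\mathfrak q_0)_{\mathbb C}=\bigcap_{V\in\mathcal V}\mathfrak l_V.\tag{8}$$

We claim that $\kappa(\mathfrak q,\cdot)=0$ near $b$. In case 1 this holds because $\mathfrak q=\mathfrak p$. In case 2, the components outside $\mathcal V$ vanish near $b$ by analyticity, so the claim follows from (3) and (F3).

For $A\in\mathfrak q$ we thus have $\mathcal L_{\tilde A}\omega=-\operatorname{ad}(A)\,\omega$, and hence $\tilde A\kappa=-A\kappa$. In particular, Section 3 applies with $\mathfrak q$ in place of $\mathfrak p$.

**Normalizing the unipotent part.** Write the Jordan decomposition as $p=s\,e^X$, with $s$ semisimple and $X\in\mathfrak p$ ad-nilpotent. Write $X=N+Z$ with $N\in\mathfrak q_0$ and $Z\in\mathfrak q_+$. Then $N$ is ad-nilpotent. By Jacobson–Morozov, complete it to a triple $N,H,N^-$ in $\mathfrak q_0$, taking the zero triple if $N=0$.

Each graded piece of $\mathfrak q_+$ is the direct sum of the image of $\operatorname{ad}N$ and the kernel of $\operatorname{ad}N^-$. Conjugating by elements of $\exp\mathfrak q_+$, degree by degree, we arrange that $[N^-,Z]=0$. This amounts to moving $b$ by $P_+$.

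The tensor $D^m\kappa(b)$ is fixed by $p$ and lies in an algebraic representation. It is therefore annihilated by $X$. By equivariance,
$$(\tilde X\tilde Y_1\cdots\tilde Y_m\kappa)(b)=0\qquad\text{for all }m\geq0\text{ and }Y_i\in\mathfrak g.\tag{9}$$

**Vanishing of $Z$.** Suppose $Z\ne0$. Let $Z'\in\mathfrak q_+$ be given by Lemma 2 for the grading of $\mathfrak q$. Fix $V\in\mathcal V$.

Let $\mathbb W\subset\ker\partial^*$ be the complex span of the values of $\kappa$ on a small neighbourhood of $b$. It is a $\mathfrak q$-module, and $\mathbb W/\mathfrak q_+\mathbb W$ is a completely reducible $\mathfrak q_0$-module. The projection $\mathbb W\to V$ is $\mathfrak p$-equivariant and kills $\mathfrak q_+\mathbb W$.

Since $j_b\kappa_V\ne0$, some irreducible summand $V'$ of $\mathbb W/\mathfrak q_+\mathbb W$ has both of the following properties:

- it maps onto $V$;
- the corresponding $V'$-valued component $f$ of $\kappa$ has $j_bf\neq0$.

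Let $\mathfrak n$ be the sum of the positive root spaces. The surjection $V'/\mathfrak nV'\to V/\mathfrak nV$ of one-dimensional $\mathfrak h$-modules shows that $V'$ and $V$ have the same lowest weight. Thus $\mathfrak l_{V'}=\mathfrak l_V$.

By (9), $N+Z$ kills $j_bf\in\widehat J(V')$. By Lemma 2, $Z'$ is not injective on $\widehat J(V')$. By Lemma 1, $Z'\in\mathfrak l_V$. This holds for all $V\in\mathcal V$, so (8) gives $Z'\in\mathfrak q_0\cap\mathfrak q_+=0$. This contradiction proves that $X\in\mathfrak q_0$.

**The semisimple part.** The affine space
$$\{E'\in E_{\mathfrak q}+\mathfrak q_+:[X,E']=0\}$$
is now nonempty. It is preserved by $s$, so it contains a fixed point of $s$, and hence of $p$. After moving $b$ by $\exp\mathfrak q_+$ once more, $p$ fixes $E_{\mathfrak q}$ and therefore preserves $\mathfrak q_-$. By (2),
$$\varphi(\pi\exp(b,Y))=\pi\exp(b,pY)\qquad\text{for small }Y\in\mathfrak q_-.$$
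If $\mathfrak q=\mathfrak p$, this linearizes $\varphi$ on $M$. In general it linearizes the induced map on the twistor space.

For an infinitesimal automorphism, the time-$t$ map has holonomy $e^{t\xi}$ for some $\xi\in\mathfrak p$. For small $t\ne0$, every vector fixed by $e^{t\xi}$ is killed by $\operatorname{ad}\xi$. Applying the above to such a map gives $[\xi,E_{\mathfrak q}]=0$, which linearizes the whole flow. ∎

The Corollary follows: the conformal parabolic is maximal, and by (F1) the harmonic curvature of a connected non-flat analytic geometry has finite order at every point.

## 5. Proof of Theorem B

The curves used below are those of [NO, FM, CM, MN]. The new input is infinite-order vanishing of $\kappa_H$ on the limit set, which overcomes any polynomial growth of the holonomy.

Write the Jordan decomposition of the holonomy as $p=s\,e^Z$. The boundedness hypothesis implies that $e^Z$ acts trivially on $\mathfrak g/\mathfrak p$, so $Z\in\mathfrak g_k$. Since $s$ fixes a point of $E+\mathfrak p_+$, we may choose $b$ so that $s\in G_0$. If $Z=0$, then $\varphi$ is linear in normal coordinates. Assume from now on that $Z\ne0$.

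The eigenvalues of $s$ have modulus one on $\mathfrak g_-$ and on its dual $\mathfrak p_+$. These subspaces generate $\mathfrak g$, so $s$ preserves a Euclidean norm on $\mathfrak g$.

The fixed algebra $\mathfrak g^s$ is reductive and contains $E$ and $Z$. The graded Jacobson–Morozov theorem gives $s$-fixed elements $A\in\mathfrak g_0$ and $Y\in\mathfrak g_{-k}$ with
$$[Z,Y]=A,\qquad[A,Z]=2Z,\qquad[A,Y]=-2Y.$$
Put $\gamma(t)=\exp(b,tY)$ and $\Phi(t,W)=\exp(\gamma(t),W)$. Choose $\varepsilon,\delta>0$ so that $\Phi$ is defined, and takes values in the domain of $\varphi$, for $|t|\le\varepsilon$ and $W\in\mathfrak g$ with $|W|\le2\delta$. Let $\mathfrak c$ be the centralizer of $Z$ in $\mathfrak g$.

**Step 1: $\kappa_H$ vanishes to infinite order at $\exp(b,W)$ for $W\in\mathfrak c$ with $|W|\le\delta$.**

For such $W$, equation (2) gives $\varphi(\exp(b,W))=\exp(b,sW)\,p$. Hence, for all $m,n\geq0$,
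$$D^m\kappa_H(\exp(b,s^nW))=s^ne^{nZ}\cdot D^m\kappa_H(\exp(b,W)).$$
The left side is bounded in $n$, and so is $s^{-n}$. The polynomial $n\mapsto e^{nZ}\cdot D^m\kappa_H(\exp(b,W))$ is therefore constant. Thus $Z$ kills the infinite jet of each $\kappa_V$ at $\exp(b,W)$. By (4) and Lemma 1, these jets vanish.

**Step 2: an orbit converging to $x$.**

For $t\ge0$ and $t'=t/(1+t)$, the standard generators of $\mathfrak{sl}_2$ satisfy, in $SL_2(\mathbb R)$,
$$e^Ze^{tY}=e^{t'Y}e^{\log(1+t)A}e^{Z/(1+t)}.$$
It follows that
$$\varphi(\gamma(t))=\gamma(t')\,e^{\log(1+t)A}e^{Z/(1+t)}s\qquad(0\le t\le\varepsilon).$$
Indeed, both curves start at $bp$, and both have constant $\omega$-velocity $Y$. For $t>0$ we can rewrite this as
$$\varphi\big(\gamma(t)e^{-Z/t}\big)=\gamma(t')e^{-Z/t'}e^{\log(1+t)A}s.\tag{10}$$

Fix $0<\tau\le\varepsilon$ and put
$$\lambda_n=1+n\tau,\qquad \tau_n=\tau/\lambda_n,\qquad h_n=e^{-Z/\tau_n}e^{(\log\lambda_n)A}s^n,\qquad b_n=\gamma(\tau_n)h_n.$$
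By (10), $\varphi(b_n)=b_{n+1}$ for all $n\ge0$.

**Step 3: flatness near $\pi\gamma(\tau)$.**

Since $[Y,\mathfrak g_-]=0$, every $W\in\mathfrak g_-$ is a sum of lowest weight vectors $W_j$ of $A$-weight $-j\le0$. In particular $(\operatorname{ad}Z)^{j+1}W_j=0$, and so
$$h_nW=\sum_j\sum_{i=0}^j\frac{(-\tau)^{-i}}{i!}\,\lambda_n^{\,i-j}\,(\operatorname{ad}Z)^is^nW_j .$$
The terms with $i=j$ add up to an element $W'_n\in\mathfrak c$. There is a constant $C=C(\tau)$ such that
$$|W'_n|\le C|W|,\qquad |h_nW-W'_n|\le C|W|/\lambda_n.$$

Let $|W|<\delta/C$. For $0\le t\le1$, the path $\exp(b_n,tW)=\Phi(\tau_n,t\,h_nW)\,h_n$ lies in the domain of $\varphi$. By (2), $\varphi$ maps it to $\exp(b_{n+1},tW)$. Therefore
$$\kappa_H(\exp(b_0,W))=h_n^{-1}\cdot\kappa_H\big(\Phi(\tau_n,h_nW)\big).\tag{11}$$

The point $(\tau_n,h_nW)$ is at distance $O(1/n)$ from $(0,W'_n)$, where $\kappa_H\circ\Phi$ vanishes to infinite order by Step 1. Taylor's theorem on the compact convex set $\{|t|\le\varepsilon,\ |W|\le2\delta\}$ gives
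$$\kappa_H(\Phi(\tau_n,h_nW))=O(n^{-m})\qquad\text{for every }m.$$
The operators $h_n^{-1}$ grow at most polynomially. Letting $n\to\infty$ in (11) gives $\kappa_H(\exp(b_0,W))=0$.

The points $\pi\exp(b_0,W)$ cover a neighbourhood of $\pi\gamma(\tau)$, which is flat by (F1). The union of these neighbourhoods over $0<\tau\le\varepsilon$ has $x$ in its closure. This proves the dichotomy.

A linearizable germ with derivative the identity is the identity. The last assertion of the theorem follows by applying this to $\varphi_2^{-1}\varphi_1$, or to the flow of the difference of two infinitesimal automorphisms. ∎

## 6. Proof of Theorem C

Freeness follows from Theorem B and analyticity. For properness, we use the standard fact that the automorphism group acts properly on $B$; see [Kb, §I.3].

Suppose automorphisms $\varphi_n$ carry a convergent sequence of frames to a convergent sequence of frames. Choose convergent sequences $b_n\to b$ and $b_n'$ in $B$ over the base points, and write $\varphi_n(b_n)=b'_np_n$. The images of $p_n$ in $GL(\mathfrak g/\mathfrak p)$ converge.

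By algebraicity, $P\to GL(\mathfrak g/\mathfrak p)$ has closed image, and its kernel is a finite extension of $\exp\mathfrak g_k$. After passing to a subsequence and changing the convergent sequence $b'_n$, we may assume that $p_n=e^{Z_n}$ with $Z_n\in\mathfrak g_k$. It suffices to show that $(Z_n)$ is bounded.

If it is not, we may assume that $t_n=|Z_n|^{1/k}\to\infty$ and $t_n^{-k}Z_n\to Z\ne0$. Choose $V$ and $d_0$ such that $j_b\kappa_V$ has a nonzero component of degree $d_0$. The jets $F^n=j_{b_n}\kappa_V$ and $G^n=j_{b'_n}\kappa_V$ converge in each degree, and $G^n=e^{Z_n}F^n$.

Let $\Delta_n$ multiply $J_d$ by $t_n^{-d}$. Fix norms on the spaces $J_d$ and put
$$c_n=\max_{d\le d_0}t_n^{-d}|F^n_d|.$$
For large $n$, $c_n$ is at least a positive constant times $t_n^{-d_0}$. We have
$$c_n^{-1}\Delta_nG^n=e^{t_n^{-k}Z_n}\,c_n^{-1}\Delta_nF^n.$$
In each degree $d>d_0$, both $c_n^{-1}\Delta_nF^n$ and $c_n^{-1}\Delta_nG^n$ tend to zero. A subsequence of $c_n^{-1}\Delta_nF^n$ therefore converges degreewise to a nonzero $F\in J$ with $e^ZF\in J$. This contradicts (4) and Lemma 1. ∎

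## 7. Proof of Theorem D

On the cube $(-1,1)^3$, let $g_0=dx^2+2\,dy\,dz$ and $\nu=x^2+2yz$. Consider
$$\eta=(2yz-x^2)\,\partial_x+(1-2x)y\,\partial_y-(1+2x)z\,\partial_z .$$
The origin is an isolated zero of $\eta$, while its linear part vanishes on a line. So $\eta$ is not conjugate to its linear part, even topologically.

Where $\nu\neq0$, use the inverted coordinates $(t,u,v)=(x,y,z)/\nu$. Then
$$g_0=\nu^2(dt^2+2\,du\,dv),\qquad \nu^{-1}=t^2+2uv,\qquad\eta=\partial_t+u\partial_u-v\partial_v.$$
The functions $a=ue^{-t}$ and $c=ve^t$, and the form $v\,du$, are $\eta$-invariant. Put
$$R=\big((ac)^2+a^{-2}+c^{-2}\big)^{1/2}\ge1,\qquad\psi=e^{-R^2},$$
with $\psi=0$ where $ac=0$. Then $\psi$ is a smooth function of $(a,c)$. On $\{\nu\neq0\}$, the field $\eta$ is conformal for the Lorentzian metric
$$g=\nu^2\big(dt^2+2\,du\,dv+\psi v^2du^2\big).$$

**Smoothness across $\nu=0$.** We claim that $R\ge1/(4|\nu|)$ when $|\nu|$ is small. This is clear if $|ac|=|uv|\ge1/(4|\nu|)$. Otherwise $t^2\ge1/(2|\nu|)$. Since $|u|,|v|\le1/|\nu|$, we then have
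$$R\ge\max(|a|^{-1},|c|^{-1})\ge|\nu|e^{|t|}\ge|\nu|\exp\big((2|\nu|)^{-1/2}\big),$$
which proves the claim.

On functions of $(a,c)$ we have $\partial_t=c\partial_c-a\partial_a$, $\partial_u=(v/c)\partial_a$ and $\partial_v=(u/a)\partial_c$. Also $|a|^{\pm1},|c|^{\pm1}\le R^2$. Hence each $(x,y,z)$-derivative of a coefficient of $g-g_0$ is $O(|\nu|^{-m}R^me^{-R^2})$ for some $m$. By the claim, it tends to zero faster than every power of $|\nu|$.

So $g$ extends smoothly across $\nu=0$, where it equals $g_0$. By continuity, $\eta$ is conformal on the whole cube.

**No open set is conformally flat.** For a metric $dt^2+2\,du\,dv+h\,du^2$, direct computation gives
$$\nabla_{\partial_i}\partial_j=0,\qquad \mathrm{Ric}(\partial_i,\partial_j)=0\quad(i,j\in\{t,v\}),\qquad \mathrm{Scal}=h_{vv}.$$
If $S$ is the Schouten tensor, the Cotton tensor therefore has the component
$$(\nabla_{\partial_v}S)(\partial_t,\partial_t)-(\nabla_{\partial_t}S)(\partial_v,\partial_t)=-\tfrac14h_{vvv}.$$
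Take $h=\psi v^2$, and fix $t$ and $u\ne0$. On each half-line $\pm v>0$, the function $h$ is analytic, positive, and tends to zero at infinity. It is thus a polynomial on no interval. Hence the Cotton tensor vanishes on no open set. ∎

## 8. Sharpness

Čap and Melnick [CM] asked which types of higher-order fixed points force flatness. For analytic geometries of split type and rank at least $3$, Theorem A gives the exact answer.

**Proposition.** *Let $\mathfrak g$ be split of rank at least $3$, and let $X\in\mathfrak p$ be ad-nilpotent. The following are equivalent.*

1. *Some non-flat real-analytic geometry of type $(\mathfrak g,P)$ has an infinitesimal automorphism whose flow has holonomy $e^{tX}$ at some point of $B$.*
2. *$X$ is $P_+$-conjugate into $\mathfrak l_V$ for some component $V$ in (F2) on which $E$ acts positively.*

*Proof.* Section 4 shows that 1 implies 2, since by regularity $E$ acts positively on every $V\in\mathcal V$.

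For the converse we use the deformation of Kruglikov and The [KT1]. Since $\mathfrak g$ is split, we may take all root data real. We may assume that $X\in\mathfrak l_V$, and we put $\mathfrak q=\mathfrak q_V$. Let $\mathfrak n$ and $\mathfrak n^-$ be the sums of the positive and negative root spaces.

By Kostant's theorem for the Borel subalgebra, $\phi_V$ is a $2$-cocycle of $\mathfrak n^-$. Its values lie in $\mathfrak n^-$, because $w$ changes at most two coefficients of $\theta$, and so $w\theta>0$. Also $w\theta\notin\{\alpha,r_\alpha\beta\}$, since $w^{-1}$ makes these two roots negative. Thus $\phi_V(\phi_V(\cdot,\cdot),\cdot)=0$, and $[\cdot,\cdot]-\phi_V$ is a Lie bracket on $\mathfrak n^-$.

Call this Lie algebra $\mathfrak f$, and put $\mathfrak f_0=\mathfrak n^-\cap\mathfrak q$. By (3), brackets with $\mathfrak f_0$ are undeformed, and $\mathfrak f/\mathfrak f_0\cong\mathfrak g/\mathfrak q$. The inclusion $\mathfrak f\to\mathfrak g$ therefore defines a locally homogeneous analytic Cartan geometry of type $(\mathfrak g,Q)$, with $Q$ connected [CS, §1.5]. At a point $b$ its curvature is $\phi_V$, and every element of $\mathfrak f_0$ generates the holonomy of an infinitesimal automorphism.

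The weight vector $\phi_V$ is killed by $\mathfrak f_0$, so all curvature values lie in $U(\mathfrak n)\phi_V$. This space lies in $\ker\partial^*$ and has positive $E$-degrees. The correspondence space of type $(\mathfrak g,P)$ is therefore regular, normal and non-flat. If $P$ is disconnected, we form it for the identity component and then extend the structure group.

Finally, the nilpotent element $X\in\mathfrak l_V$ is $Q$-conjugate into $\mathfrak f_0$. So it is realized at some point of $bQ$. ∎
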